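\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\A{{\cal A}}
\def\H{{\cal H}}
\def\M{{\cal M}}
\def\Sch{{\cal S}}
\def\e{{\mathsf e}}
\def\d{\partial}
\def\db{\bar{\partial}}
\def\eps{\varepsilon}
\def\Re{\mathop{\rm Re}}
\def\Im{\mathop{\rm Im}}
\def\Pf{\mathop{\rm Pf}}
\def\qed{\hfill$\square$\medskip}

\begin{document}

\title{Blow-up rates of Schwartz solutions\\ to the Novikov--Veselov equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The subject of this article is the formation of singularities for the Novikov--Veselov (NV) equation at zero energy \cite{VN},
\begin{equation}\label{nv}
U_t=\d^3U+\db^3U+3\d(VU)+3\db(\bar VU),\qquad \db V=\d U,
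\end{equation}
where $U$ is real, $z=x+iy$, $\d=\d_z$ and $\db=\d_{\bar z}$. Taimanov and Tsarev \cite[Theorem 4]{TT} used the Moutard transformation to find a solution which has smooth rational data, decaying as $|z|^{-3}$, and blows up in finite time. It does so at two points, at the rate $(T-t)^{-1}$. We pass to Schwartz data and ask where and how fast a solution can blow up.

A {\it Schwartz solution} on an interval $I$ is a solution with $U\in C^\infty(I;\Sch(\R^2))$ and $V\to0$ as $z\to\infty$. If $I$ ends at $T<\infty$, we call $z_0$ a {\it blow-up point} when $U$ is unbounded near $(z_0,T)$. Its {\it rate} and its {\it mass} are
$$
\M(t)=\max_{|z-z_0|\le r_0}|U(z,t)|,\qquad
\lim_{r\to0}\,\lim_{t\to T}\int_{|z-z_0|<r}U\,dx\,dy,
$$
where $r_0$ is small and fixed. The point is {\it simple} if its mass is $2\pi$. This is the mass of the lump $2f/(f+|z|^2)^2$, $f>0$, and we shall see that it is the least possible value.

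The main results are the following.

\begin{itemize}
\item
{\sl Take any distinct points $z_1,\dots,z_N$ and any smooth functions $f_1,\dots,f_N$ which are positive for $t<T$ and vanish at $T$. There is a Schwartz solution which blows up exactly at these points, and each $z_j$ is simple with $\M\sim2/f_j$ (see Theorem \ref{t-main}).}

\item
{\sl Conversely, at a simple blow-up point of an arbitrary Schwartz solution $\M\sim2/f$ for such a function $f$. At any blow-up point, simple or not, either $\M\sim c(T-t)^{-\alpha}$ with $\alpha$ rational, or $\M$ grows faster than every power (see Theorem \ref{t-rates}).}

\item
{\sl For every positive $f\in\Sch(\R)$ there is a global Schwartz solution with $\|U(t)\|_{L^\infty}\sim2/f(t)$ as $t\to+\infty$ (see Theorem \ref{t-inf}).}
\end{itemize}

Equation (\ref{nv}) is locally well-posed in $H^s$ for $s>-1$ \cite{CCR}, and its solutions are global if $-\Delta-4U\ge0$ \cite{P,MP,NPT}. The remaining data are called supercritical. For them the blow-up results we know in the literature are the explicit rational solutions of \cite{TT}, their relatives (see \cite{KM}), and numerical experiments \cite{KK}. It is suggested in \cite{CM} that supercritical data lead to blow-up in finite time. Stationary rational solutions are exceptions to this rule, and Theorem \ref{t-inf} gives exceptions in the Schwartz class.

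For other equations, blow-up at prescribed points goes back to Merle \cite{Me}, and the idea of determining the rate by the radiation appears in \cite{JLR}. The closest analogue of Theorem \ref{t-rates} is the division of single-bubble rates into quantized and exotic ones for the Calogero--Moser derivative NLS equation \cite{JKKK}.

We construct solutions by the double Moutard transformation of \cite{TT}, but apply it to a small nonzero solution given by the $\bar\partial$-method \cite{BLMP}. The size of each lump is then a functional of the scattering data, and we show that it can be prescribed as a function of time. For the converse we prove that every Schwartz solution has a tau function which stays smooth at the blow-up time (Theorem \ref{t-tau}). Here we borrow the Grassmannian picture of Segal and Wilson \cite{SW}, and the isotropic subspaces and Pfaffians of the BKP theory \cite{DJKM,Sh}.

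\section{The Moutard transformation and the $\bar\partial$-problem}

\subsection{The double Moutard transformation}

Put $H=\d\db+U$ and $A=\d^3+\db^3+3V\d+3\bar V\db$. Both operators are real. If $\db V=\d U$, then (\ref{nv}) is equivalent to
\begin{equation}\label{triple}
H_t+HA+A^\top H=0,
\end{equation}
where $A^\top$ is the formal transpose. The left-hand side is the operator of multiplication by the difference of the two sides of (\ref{nv}).

\begin{proposition}[\cite{AN,HLL,TT}]\label{p-mout}
Let $(U,V)$ solve (\ref{nv}), and let $F$ be a complex solution of $HF=0$, $F_t=AF$. Put $J=\bar F\d F-F\d\bar F$ and
$$
\Theta=\bar F\d^3F-F\d^3\bar F+2(\d^2\bar F\,\d F-\d\bar F\,\d^2F)+3VJ .
$$
The form $\Omega_F=2\Re(J\,dz+\Theta\,dt)$ is closed. If $d\tau=\Omega_F$ and $\tau>0$, then
\begin{equation}\label{mout}
\widetilde U=U+2\d\db\log\tau,\qquad \widetilde V=V+2\d^2\log\tau
\end{equation}
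solve (\ref{nv}).
\end{proposition}

This is the composition of the extended Moutard transformations \cite[Proposition 3]{TT} defined by $\Re F$ and $\tau/\Re F$, continued across the zeros of $\Re F$. At a zero of $F$ we have
\begin{equation}\label{zero}
\d\tau=\d^2\tau=0,\qquad \tau_t=4\Re(\d^2\bar F\,\d F-\d\bar F\,\d^2F).
\end{equation}

{\sc Example.} For $z\ne0$ take $U=0$, $V=-2/z^2$, $F=Q/z$ and $\tau=1+|F|^2$, where
$$
Q=\sum_{j=0}^nc_jt^{n-j}z^{3j},\qquad c_0=1,\qquad c_{j+1}=\frac{(n-j)c_j}{(3j+3)(3j+2)(3j-2)} .
$$
The recursion says that $F_t=AF$. We get $\widetilde U=2\d\db\log(|z|^2+|Q|^2)$ and $\widetilde V=2\d^2\log(|z|^2+|Q|^2)$. This solution is smooth for $t<0$, $\widetilde U$ decays as $|z|^{-6n}$, and $\widetilde U(0,t)=2t^{-2n}$. So even rational blow-up solutions can decay faster than any given power.

\begin{lemma}\label{l-prof}
Let $\tau$ be smooth near $(z_0,T)$ and positive for $t<T$, and let $\tau(z,T)=c|z-z_0|^2+O(|z-z_0|^3)$ with $c>0$. Let $z(t)$ be the critical point of $\tau(\cdot,t)$ near $z_0$, and put $f(t)=\tau(z(t),t)/c$, $\zeta=z-z(t)$. Then $z(t)$ and $f(t)$ are smooth up to $T$. If $U-2\d\db\log\tau$ is bounded, then
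\begin{equation}\label{prof}
U=\frac{2f}{(f+|\zeta|^2)^2}+O\Big(1+\frac{T-t+|\zeta|}{f+|\zeta|^2}\Big),
\end{equation}
the point $z_0$ is simple, and $\M\sim2/f$.
\end{lemma}

{\sc Proof.} Smoothness follows from the implicit function theorem. We have $\tau/c=f+|\zeta|^2+E$, where $\nabla^jE=O((T-t+|\zeta|)|\zeta|^{2-j})$ for $j\le2$. This gives (\ref{prof}), whose remainder is uniformly $o(1/f)$. The mass is found from Green's formula. \qed

\subsection{The bilinear identity}

Let $\theta=kz+k^3t$ and $\e=e^{\bar\theta-\theta}$. Consider, on $\C$ or outside a disc centered at $0$, the $\R$-linear equation
\begin{equation}\label{dbar}
\d_{\bar k}X=b\bar X,\qquad b=\beta(k)/\bar k,\qquad \beta(-k)=\overline{\beta(k)},
\end{equation}
with bounded, rapidly decreasing $b$. For two solutions the function
$$
\d_{\bar k}\big(X(k)Y(-k)/k\big)=2|k|^{-2}\Re\big(\beta\,\overline{X(k)}\,Y(-k)\big)
$$
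is real. By the Stokes formula the symmetric form
\begin{equation}\label{form}
\langle X,Y\rangle=\Im\frac1{2\pi i}\oint_{|k|=r}X(k)Y(-k)\frac{dk}k
\end{equation}
does not depend on $r$.

If $e^{-\theta}X$ grows at most polynomially, then it has an asymptotic Laurent expansion at $k=\infty$. By the similarity principle $e^{-\theta}X$ is a holomorphic function times the exponential of a bounded function, so this expansion vanishes only for $X=0$. For two such solutions let $[X,Y]$ be the constant term in the expansion of $X(k)Y(-k)$. Then $\langle X,Y\rangle=\Im[X,Y]$.

\subsection{Small solutions via the $\bar\partial$-problem}\label{ss-small}

Let $b$ be supported in $|k|\ge1$, with small norm $\|b\|=\|b\|_{L^3}+\|k^3b\|_{L^1}$. Define the antilinear operators
$$
Kg(k)=\frac1\pi\int\frac{(b\,\e\,\bar g)(\kappa)}{k-\kappa}\,d^2\kappa,\qquad
K_0g=Kg-Kg(0),\qquad S=\sum_{n\ {\rm odd}}K^n .
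$$
Put $\mu=\sum_{n\ge0}K^n1$ and $\nu=\sum_{n\ge0}K_0^n1$. In the disc $|k|<1$ write
$$
\mu=\sum_a\mu_ak^a,\qquad \nu=\sum_a\nu_ak^a,\qquad S(\kappa^{-c})=\sum_as_{ac}k^a\quad(c\ge0),
$$
and at infinity write $\mu=1+\mu^{(1)}/k+\dots$. All coefficients are functions of $(z,t)$. Let $\A^\sigma$, $\sigma\ge0$, be the Banach algebra of functions
$$
h(t)=h_\infty+\int\hat h(\eta)e^{-2i\eta t}d\eta,\qquad \|h\|_\sigma=|h_\infty|+\int(1+|\eta|)^\sigma|\hat h|\,d\eta .
$$

\begin{lemma}\label{l-est}
1) For fixed $z$ the following functions of $t$ depend real-analytically on small $b$, with bounds independent of $z$:
$$
\mu_a\in\A^1,\quad \nu_a\in\A^{5/3},\quad \nabla^j\nu_a\in\A^1\ (j\le2),\quad
\nabla^j\mu_a,\ \nabla^js_{ac}\in\A^0\ (j\le3).
$$

2) If also $b\in\Sch$, then $s_{ac}\in C^\infty(\R;\Sch(\R^2))$, while $\mu_a-\delta_{a0}$ and $\mu^{(1)}$ are smooth and tend to zero with all derivatives as $z\to\infty$.
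\end{lemma}

{\sc Proof.} The $n$-th term of each series is an integral over $\kappa_1,\dots,\kappa_n$. Its integrand is a kernel times the factors $(b\e)(\kappa_j)$, every second of which is conjugated. The kernel is bounded by $\Lambda=\prod_{j<n}|\kappa_j-\kappa_{j+1}|^{-1}$. For $\nu_a$ it is bounded by $\Lambda/|\kappa_1\kappa_n|$, because $K_0$ has the kernel $k/(\pi\kappa(k-\kappa))$.

By H\"older's inequality and $|k|\le|k-\kappa|+|\kappa|$,
$$
\int\frac{|b(\kappa)|\,d^2\kappa}{|k-\kappa|\,|\kappa|^\epsilon}\le C|k|^{-\epsilon}\|b\|_{L^1\cap L^3},\qquad \epsilon=0,1 .
$$
Integrating from both ends of the chain towards $\kappa_i$, we get for each $i$
\begin{equation}\label{chain}
\int\frac{\Lambda}{|\kappa_1\kappa_n|^{\epsilon}}\prod_j|b_j(\kappa_j)|\le
C^{n-1}\|k^{-2\epsilon}b_i\|_{L^1}\prod_{j\ne i}\|b_j\|_{L^1\cap L^3}.
\end{equation}
Split the integral according to which $|\kappa_i|$ is largest. The time frequency is then at most $n|\kappa_i|^3$, and each spatial derivative costs at most $2n|\kappa_i|$. In 1) the total power of $|\kappa_i|$ is at most $3$ for $\mu_a,s_{ac}$ and at most $5$ for $\nu_a$. So the $n$-th term is an $\R$-multilinear map of norm at most $C^n$, which proves 1).

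If $b\in\Sch$, any power of $|\kappa_i|$ is allowed. This gives smoothness, and the Riemann--Lebesgue lemma gives the decay. In $s_{ac}$ only odd $n$ occur. A common shift $\kappa_j\to\kappa_j+\lambda$ preserves the differences $\kappa_j-\kappa_{j+1}$, and for odd $n$ it multiplies the $z$-dependent exponential by $e^{\bar\lambda\bar z-\lambda z}$. Integrating by parts $m$ times along these shifts gains $|z|^{-m}$ and alters at most $m$ factors. By (\ref{chain}) the $n$-th term, and each of its derivatives, is $O(|z|^{-m}n^{m'}(C\|b\|)^{n-m-1})$ locally uniformly in $t$, for some $m'$ and an absolute constant $C$. This is summable in $n$. \qed

The first part of the next proposition is a known consequence of the $\bar\partial$-method \cite{BLMP,MP}. We include a proof since the same argument gives the second part.

\begin{proposition}\label{p-small}
Let $b\in\Sch$ be as above and have the symmetry in (\ref{dbar}). Put $\psi=e^\theta\mu$, $U=-\db\mu^{(1)}$, $V=-\d\mu^{(1)}$.

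1) The function $\mu_0$ is real, $\nu=\mu/\mu_0$, $H\psi=0$, $\psi_t=A\psi$, and $(U,V)$ is a global Schwartz solution.

2) For $|k|,|l|<1$ let
$$
\rho(k,l)=e^{\theta(k)+\overline{\theta(l)}}\,(Sg_l)(k),\qquad g_l(\kappa)=\mu(l)-\frac l{\kappa+l}.
$$
Then $\db\rho(k,l)=\overline{\psi(l)}\,\db\psi(k)$. Moreover $\db\mu_a\in C^\infty(\R;\Sch)$.
\end{proposition}

{\sc Proof.} The function $\psi$ solves (\ref{dbar}), and so does $D\psi$ for every real differential operator $D$ in $x,y,t$. Computing $\langle\psi,\psi\rangle$ at $0$ and at $\infty$ we get $\Im\mu_0^2=0$. As $\mu_0$ is close to $1$, it is real. Hence $\mu/\mu_0=1+K_0(\mu/\mu_0)$, that is, $\mu/\mu_0=\nu$. We use the following fact.

\medskip
$(*)$ {\sl If $X$ solves (\ref{dbar}) on $\C$, $X(0)$ is real and $e^{-\theta}X$ is bounded, then $X$ is a real multiple of $\psi$.}
\medskip

\noindent Indeed, $m=e^{-\theta}X$ satisfies $m=c+Km$ with a constant $c$, and $\Im c=\langle X,\psi\rangle=\Im(X(0)\mu_0)=0$.

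For $X=\d\db\psi$ we have $e^{-\theta}X\to\db\mu^{(1)}$. So $U$ is real and $H\psi=0$. By the choice of $V$, $(*)$ also applies to $X=\psi_t-A\psi$ and gives $X=[X,\psi]\psi$. For real $D$ the number $[D\psi,\psi]$ is real, so for complex $D$ the numbers $[D\psi,\psi]$ and $[\bar D\psi,\psi]$ are conjugate. Since $[\db^j\psi,\psi]=0$ for $j\ge1$, we get $[A\psi,\psi]=0$. Also $[\psi_t,\psi]=0$, because $k^3\mu(k)\mu(-k)$ is odd. Thus $X=0$. As $\psi(0)=\mu_0\neq0$, equation (\ref{nv}) follows.

For $c\in\C$ and $l\ne0$ put $Y=e^\theta(1-K)^{-1}(ce^{\theta(l)}g_l)$ and $p=c\psi(l)$. The function $Y$ solves (\ref{dbar}) away from the pole $-cl/(k+l)$, and $e^{-\theta}Y\to p$ at infinity. Computing $\langle Y,\psi\rangle$ at $\infty$ and by residues, we get $\Im p=\Im(Y(0)\mu_0+p)$. So $Y(0)$ is real. The polar part does not depend on $z$, hence $(*)$ applies to
$$
\d_xY-(p\d+\bar p\db)\psi\qquad\mbox{and}\qquad \d_yY-(ip\d-i\bar p\db)\psi .
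$$
Therefore $\db Y-\bar p\,\db\psi$ is a complex multiple of $\psi$. Letting $k\to\infty$ we find that the factor is $c\,\db\psi(l)$. The terms containing $\bar c$ give the identity for $\rho$.

For $l=0$ this identity reads $\mu_0\db\mu_a=\db(\mu_0s_{a0})$. By Lemma \ref{l-est}, $\db\mu_a$ and $U=-\d\db\mu_0/\mu_0$ belong to $C^\infty(\R;\Sch)$, and $V\to0$. \qed

\section{Prescribed blow-up via the Moutard transformation}

\subsection{Schwartz solutions with lumps}

{\sc Main construction.} Let $b$ be as in Proposition \ref{p-small}, and let $P(z,t)\ne0$ be a polynomial with $P_t=\d^3P$. Apply the operator $P(\d_k,0)$ to $\psi(k)$ at $k=0$. Apply it to $\rho(k,l)$ as well, together with its conjugate in $l$, at $k=l=0$. We obtain
\begin{equation}\label{Frho}
F=\sum_a\mu_a\,\d^aP,\qquad \rho=\sum_{a,c}\rho_{ac}\,\d^aP\,\overline{\d^cP},
\end{equation}
where $\rho_{a0}=\mu_0s_{a0}$ and $\rho_{ac}=\bar\mu_cs_{a0}+(-1)^cs_{ac}$ for $c\ge1$. Then $HF=0$, $F_t=AF$ and $\db\rho=\bar F\db F$. We put
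$$
\tau=|F|^2-2\rho .
$$

\begin{proposition}\label{p-main}
The function $\tau$ is real and $d\tau=\Omega_F$. On every time interval on which $\tau>0$, formula (\ref{mout}) gives a Schwartz solution.
\end{proposition}

{\sc Proof.} Let $\tau'$ be a real primitive of $\Omega_F$. We have $\db\tau=\bar J=\db\tau'$, and $\rho$ and $\db F$ are Schwartz functions of $z$. So $\tau-\tau'$ is entire in $z$ and its imaginary part tends to zero. Hence it is a real function of $t$ alone. Modulo Schwartz functions both $\tau_t$ and $2\Re\Theta$ equal $(|F|^2)_t$, so this function is constant.

By Lemma \ref{l-est}, $F/P\to1$ with all derivatives as $z\to\infty$. For large $|z|$,
$$
\d\db\log\tau=2\Re\d(\db F/F)+\d\db\log(1-2\rho/|F|^2),
$$
which decreases rapidly with all derivatives. Also $\d^2\log\tau\to0$. \qed

\subsection{Blow-up in finite time}

\begin{theorem}\label{t-main}
Let $z_1,\dots,z_N\in\C$ be distinct, and let $f_1,\dots,f_N\in C^\infty[0,T]$ be positive for $t<T$ and vanish at $T$. There is a Schwartz solution on some interval $[t_0,T)$ which extends smoothly to $t=T$ outside $\{z_1,\dots,z_N\}$ and near $z_j$ has the form (\ref{prof}) with $f=f_j$, $\zeta=z-z_j$. Each $z_j$ is a simple blow-up point with $\M\sim2/f_j$.
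\end{theorem}

{\sc Proof.} {\it Step 1: scaling.} Shift time so that $T=0$, and extend the $f_j$ smoothly. Equation (\ref{nv}) is invariant under $U\to L^2U(Lz,L^3t)$. So it suffices to treat, for one large $L$, the points and functions
$$
Z_j=Lz_j,\qquad f_j^L(t)=L^2f_j(t/L^3).
$$
Since $f_j(0)=0$, we have $f_j^L=O(1/L)$ in every $C^m[-4,4]$. Below, constants do not depend on $L$.

Take $P(z,0)=\prod(z-Z_j)$. Put $p_j=P/\d P(Z_j,0)$ and $\tau_j=\tau/|\d P(Z_j,0)|^2$. By homogeneity $p_j=z-Z_j+O(1/L)$ coefficientwise, as a polynomial in $z-Z_j$ and $t$. We look for $b$ such that
\begin{equation}\label{goal}
F(Z_j,t)=0,\qquad \tau_j(Z_j,t)=c_jf_j^L(t)\qquad\mbox{for }|t|\le1,
\end{equation}
where $c_j=\Re\d\db\tau_j(Z_j,0)$.

To avoid a loss of derivatives we work with
$$
\Phi_j=\sum_a\nu_a\d^ap_j,\qquad G_j=4\Re\big(\mu_0^2(\d^2\bar\Phi_j\,\d\Phi_j-\d\bar\Phi_j\,\d^2\Phi_j)\big).
$$
We have $F=\d P(Z_j,0)\,\mu_0\Phi_j$, and by (\ref{zero}) $\d_t\tau_j=G_j$ wherever $\Phi_j=0$. Let
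$$
v(z,t)=-\frac2\pi\int\beta\,\e\,|k|^{-4}d^2k .
$$
This function is real and $v_t=\d^3v+\db^3v$. The parts of $\nu_1$ and $s_{11}$ which are linear in $b$ equal $\db v/2$ and $v/2$. Hence at $z=Z_j$
\begin{equation}\label{rem}
\Phi_j=\tfrac12\db v+R_j,\qquad G_j=v_t+R_j',\qquad \Re\tau_j|_{t=0}=v|_{t=0}+R_j'' ,
\end{equation}
with the following remainders. Fix a smooth $\chi(t)$, $0\le\chi\le1$, which equals $1$ on $[-2,2]$ and is supported in $[-3,3]$. By Lemma \ref{l-est}, $\chi R_j\in\A^{5/3}$, $\chi R_j'\in\A^1$ and $R_j''\in\R$ are analytic in $b$. They are $O(1/L+\|b\|^2)$, and their differentials are $O(1/L+\|b\|)$. Also $c_j=1+O(1/L+\|b\|)$, with bounded differential.

\medskip
{\it Step 2: the linear problem.} Let $B$ be the Banach space of collections $u=(g_j,h_j)_{j\le N}$ of functions supported in $[-4,4]$, with complex $g_j\in\A^{5/3}$ and real $h_j\in\A^2$. Let $\Pi$ be a Fourier multiplier in $t$ whose symbol is even, belongs to $C_0^\infty$, takes values in $[0,1]$ and equals $1$ for $|\eta|\le1$. We construct a linear map $u\mapsto b$ such that $\|b\|\le C\|u\|$ and
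\begin{equation}\label{lin}
v(Z_j,\cdot)=(1-\Pi)h_j,\qquad \db v(Z_j,\cdot)=2(1-\Pi)g_j .
\end{equation}

Let $\gamma(s)=(s+i)^{1/3}$ and $k=\eta^{1/3}\gamma(s)$, where $1\le s\le2$ and $\eta\ge1$. Then $\Im k^3=\eta$. On this sector define $\beta$ by $-\frac2\pi\beta|k|^{-4}d^2k=a(s,\eta)\,ds\,d\eta$. Extend it to the opposite sector by the symmetry, and by zero elsewhere. Then
$$
v=2\Re\iint a\,e^{-2i\Im(kz)}e^{-2i\eta t}\,ds\,d\eta .
$$
For each $\eta$, conditions (\ref{lin}) prescribe the integrals of $a(\cdot,\eta)$ against the $3N$ functions
$$
e^{-2iL\eta^{1/3}\Im(\gamma(s)z_j)}\times\{1,\ \Re\gamma(s),\ \Im\gamma(s)\}.
$$
The prescribed values are $O(\delta(\eta))$, where $\delta=\sum_j(|\hat h_j(\eta)|+\eta^{-1/3}|\hat g_j(\pm\eta)|)$, summed over both signs.

Consider the Gram matrix of these functions with a fixed nonzero weight $0\le\chi_0\in C_0^\infty(1,2)$. The arc $\gamma$ is analytic and is not a segment. So the diagonal $3\times3$ blocks equal one positive definite matrix, and the other blocks tend to zero as $L\eta^{1/3}\to\infty$, by the Riemann--Lebesgue lemma. For large $L$ the matrix is therefore invertible, uniformly in $\eta\ge1$. Take for $a$ the product of $\chi_0$ and the corresponding combination of the conjugate functions. Then
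$$
|a|\le C\delta,\qquad |b|\le C\eta^{4/3}\delta,\qquad d^2k\asymp\eta^{-1/3}ds\,d\eta .
$$
This gives $\|k^3b\|_{L^1}\le C\|u\|$. For $h$ supported in $[-4,4]$ we have $(1+|\eta|)^\sigma|\hat h|\le C\|h\|_\sigma$, since $\hat h$ is its own convolution with a fixed Schwartz function. So $\sup|b|\le C\|u\|$, and $\|b\|\le C\|u\|$. If $u$ is smooth, then $b\in\Sch$. A time shift of $u$ produces the same time shift of $b\e$.

\medskip
{\it Step 3: the nonlinear problem.} The operator $\chi\Pi$ is compact on $B$. If $u=\chi\Pi u$, then comparison of $L^2$-norms shows that $\hat u$ has compact support, so $u=0$. Thus $1-\chi\Pi$ is invertible. Put $d_j=R_j''-\int_{-\infty}^0\chi R_j'\,dt$ and consider the system
\begin{equation}\label{fix}
\begin{split}
&(1-\chi\Pi)g_j+\chi R_j=0,\\
&(1-\chi\Pi)h_j+\chi\Big(d_j+\int_{-\infty}^t\chi R_j'\,dt-c_jf_j^L\Big)=0 .
\end{split}
\end{equation}
The integration raises the order from $\A^1$ to $\A^2$, so this is an equation in $B$. By Step 1 and the contraction principle it has, for large $L$, a solution with $\|u\|\le C/L$.

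We prove that $u$ is smooth by the parameter trick (cf.\ \cite{An}). Freeze the numbers $c_j,d_j$ at the values just found. In (\ref{fix}) shift by $\sigma$ all explicit functions of $t$, namely $\chi$, $f_j^L$ and $p_j$. We get an equation ${\cal F}(\sigma,u)=0$, where ${\cal F}$ is smooth and ${\cal F}_u(0,u)=1-\chi\Pi+O(1/L)$ is invertible. The curve $\sigma\mapsto u(\cdot+\sigma)$ is continuous in $B$ and solves this equation. By the implicit function theorem it is smooth near $\sigma=0$. Hence $u\in C^\infty$ and $b\in\Sch$.

By (\ref{rem}) and (\ref{lin}), for $|t|\le2$ the system (\ref{fix}) says that
$$
\Phi_j(Z_j,t)=0,\qquad \tau_j(Z_j,0)+\int_0^tG_j(Z_j,t')\,dt'=c_jf_j^L(t).
$$
This proves (\ref{goal}).

\medskip
{\it Step 4: positivity.} Let $|t|\le1$. The zeros of $P(\cdot,t)$ lie within distance $1/2$ of the points $Z_j$. So outside the discs $|z-Z_j|<1$ we have $|\d^aP|\le C|P|$, and (\ref{Frho}) gives $\tau=|P|^2(1+O(1/L))>0$. In the $j$-th disc $\tau_j=|z-Z_j|^2+O(1/L)$ in $C^2$. By (\ref{zero}) and (\ref{goal}) we have there
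$$
\tau_j\ge c_jf_j^L(t)+\tfrac12|z-Z_j|^2,\qquad \tau_j(z,0)=c_j|z-Z_j|^2+O(|z-Z_j|^3).
$$
Thus for $-1\le t\le0$ the function $\tau$ vanishes only at the points $(Z_j,0)$. It remains to apply Proposition \ref{p-main} and Lemma \ref{l-prof}. \qed

{\sc Remark 1.} The theorem gives all the rates $(T-t)^{-n}$, $n=1,2,\dots$, the rate $e^{1/(T-t)}$, and oscillating rates. Every positive continuous function on $[0,T)$ has a minorant of the kind allowed for $f_j$. So there is no upper bound on the blow-up rate of Schwartz solutions.

\subsection{Blow-up in infinite time}

\begin{theorem}\label{t-inf}
For every positive $f\in\Sch(\R)$ there is a Schwartz solution $\widetilde U$ on $\R$ with $\|\widetilde U(t)\|_{L^\infty}\sim2/f(t)$ as $t\to+\infty$. For large $t$ the operator $-\Delta-4\widetilde U(t)$ has a negative eigenvalue.
\end{theorem}

{\sc Proof.} Let $B$ now be the space of $h\in\A^4$ with $h_\infty=0$ and finite norm $\|h\|_4+\|\hat h'\|_{L^1}$. After shifting time and changing $f$ on a left half-line, we may assume that $f$ is positive and small in $B$.

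Write $w=k^3=\xi+i\eta$ and $\langle\eta\rangle=(1+\eta^2)^{1/2}$. Fix a real even $\chi_0\in C_0^\infty(\{1<|\xi|<2\})$ with integral $1$. For real $h\in\Sch$ put
$$
p=-\frac{\pi|w|^2}{2\langle\eta\rangle}\chi_0\Big(\frac\xi{\langle\eta\rangle}\Big)\hat h(\eta),\qquad q=|w|^{-2/3}p,\qquad \beta=3|w|^{2/3}p .
$$
On the support $|w|\asymp\langle\eta\rangle$ and $|p|\le C\langle\eta\rangle|\hat h|$. Since $\sup|\hat h|\le\|h\|_B$, both $\|b\|$ and the norm of $p$ in $(L^1\cap L^3)(d^2w)$ are at most $C\|h\|_B$.

Apply the main construction with $P=z$, and let $z=0$. If a function is multiplied by $\omega^m$ under $k\to\omega k$, where $\omega^3=1$, then its image under $K$ is multiplied by $\omega^{-m}$. It follows that $F(0,t)=\mu_1=0$, and that
$$
X_1=k^{-2}(1-K^2)^{-1}(\kappa^{-1}),\qquad X_2=k^{-1}S(\kappa^{-1})
$$
are functions of $w$. The functions $X_1-1/w$ and $X_2$ are regular at $0$ and vanish at infinity. For $w\ne0$ they satisfy $\d_{\bar w}X_1=q\e\bar X_2$ and $\d_{\bar w}X_2=p\e\bar X_1$, where $\e=e^{-2i\eta t}$. Hence $\tau(0,t)=2s_{11}=2X_2(0)=\sum_{n\ {\rm odd}}M_n(h)$ with
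$$
M_n(h)=-\frac2{\pi^n}\int
\frac{p(w_1)\bar q(w_2)p(w_3)\cdots p(w_n)\,e^{-2it(\eta_1-\eta_2+\dots+\eta_n)}}
{w_1(\bar w_1-\bar w_2)(w_2-w_3)\cdots(w_{n-1}-w_n)\bar w_n}\prod_j d^2w_j .
$$
In particular $M_1(h)=h$.

These multilinear maps make sense for all complex $h\in B$. By (\ref{chain}) with $\epsilon=1$, applied at the largest $|w_i|$, we have $\|M_n(h)\|_4\le C^n\|h\|_B^n$. To estimate $tM_n(h)$ in $\A^0$, integrate by parts along the common shift $w_j\to w_j+i\sigma$ and apply (\ref{chain}) at the differentiated factor. We get $\|M_n(h)\|_B\le C^n\|h\|_B^n$. By the inverse function theorem the equation $\sum M_n(h)=f$ has a small solution $h$. It is real: the map $\sum M_n$ preserves real functions, since $\tau$ is real and $\Sch$ is dense in $B$.

The equation commutes with time shifts. So $\sigma\mapsto h(\cdot+\sigma)$ is a smooth curve in $B$, and all derivatives of $h$ are bounded. Next, the common shift of the $w_j$ shows that $h_\sigma=e^{-2i\sigma t}h$ satisfies $\sum M_n^\sigma(h_\sigma)=e^{-2i\sigma t}f$. Here $M_n^\sigma$ is obtained from $M_n$ by evaluating $1/w_1$, $1/\bar w_n$ and the multipliers of $\hat h$ in $p,q$ at $w_j-i\sigma$. The same estimates show that $\sum M_n^\sigma$ is smooth in $(\sigma,h)$. By the implicit function theorem the continuous curve $h_\sigma$ is smooth in $B$, so all $t^mh$ are bounded. By interpolation $h\in\Sch$. Thus $b\in\Sch$ and $\tau(0,t)=f(t)$ for all $t$.

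By Lemma \ref{l-est}, uniformly in $t$, the function $\tau/|z|^2$ is $C^3$-close to $1$ for $|z|\ge1$, and $\tau$ is $C^3$-close to $|z|^2$ for $|z|\le1$. With (\ref{zero}) this gives $\tau>0$ everywhere, and
$$
\tau=f(t)+c(t)|z|^2+O(|z|^3)\qquad(|z|\le1).
$$
Here $c(t)-1$ is the Fourier transform of an integrable function, so $c(t)\to1$. Proposition \ref{p-main} gives a global Schwartz solution, and $\|\widetilde U\|_{L^\infty}\sim2/f$ as in Lemma \ref{l-prof}. Finally $f\widetilde U(\sqrt f z,t)\to2(1+|z|^2)^{-2}$ locally uniformly, and the quadratic form of $-\Delta-8(1+|z|^2)^{-2}$ is negative on some compactly supported function. \qed

\section{The tau function of an arbitrary solution}

In this section $U$ is any Schwartz solution on $[0,T)$, $T<\infty$. No smallness is assumed.

\subsection{Faddeev eigenfunctions}

The Faddeev fundamental solution of $\d\db$ is $G_k(z)=-\frac2\pi\Re E_1(-kz)$, where $E_1$ is the exponential integral. It is real and satisfies
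\begin{equation}\label{G}
|e^{-kz}G_k|\le\frac C{|kz|},\qquad G_k(-z)=G_{-k}(z),\qquad d_kG_k=\frac2\pi\Re\Big(e^{kz}\frac{dk}k\Big).
\end{equation}
We use the following standard consequences of (\ref{G}) (see \cite{BLMP,N,CM}). For real $U\in\Sch$ there is $R$, uniform on bounded subsets of $\Sch$, such that for $|k|\ge R$ the equation $\psi=e^{kz}-G_k*(U\psi)$ is solved by the Neumann series. The solution $\psi=e^{kz}\mu$ is continuous in $k$, and $\mu-1$ and its spatial derivatives are $O(|k|^{-1}(1+|z|)^{-1})$. A solution of $Hu=0$ with $e^{-kz}u\to0$ at infinity is zero. In the variable $k$ the function $\psi$ solves (\ref{dbar}), with the rapidly decreasing coefficient $\beta=-\frac1\pi\int e^{-\bar k\bar z}U\psi\,dx\,dy$. Finally $U=-\db\mu^{(1)}$, where $\mu=1+\mu^{(1)}/k+\dots$.

We fix $b$ and a large $R$ corresponding to $U(\cdot,0)$. The next lemma lets us keep this $R$ for all $t<T$.

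\begin{lemma}\label{l-flow}
Let $a>0$ and ${\cal X}^s=e^{a\langle z\rangle}H^s(\R^2)$. If $u_0\in{\cal X}^s$ and $H(0)u_0=0$, then the problem $Hu=0$, $u_t=Au$, $u(0)=u_0$ has a unique solution in $C^1([0,T);{\cal X}^s)$. It has the form $u={\cal U}(t)u_0$ with real bounded operators ${\cal U}(t)$.
\end{lemma}

{\sc Proof.} Let $\Gamma$ be the convolution with $\frac2\pi\log|z|$, cut off smoothly outside a neighborhood of $0$, and let $\Gamma'=\Gamma(2-H\Gamma)$. The operators $1-\Gamma'H=(1-\Gamma H)^2$ and $1-H\Gamma'=(1-H\Gamma)^2$ map ${\cal X}^s$ to ${\cal X}^{s+4}$. So $u_t=A(1-\Gamma'H)u$ is a linear ODE in ${\cal X}^s$, and every solution of our problem satisfies it. Conversely, for a solution of the ODE, (\ref{triple}) gives
$$
(Hu)_t=\big(H_t\Gamma'-A^\top(1-H\Gamma')\big)Hu .
$$
The operator in parentheses is bounded. Hence $Hu=0$ for all $t$, and $u_t=Au$. \qed

Put $\psi(\cdot,t,k)={\cal U}(t)\psi(\cdot,0,k)$ for $|k|\ge R$. This function solves (\ref{dbar}) with the same $b$. Given $t_1<T$, for large $|k|$ the Faddeev functions of $U(t)$ exist for all $t\le t_1$. Let $\phi$ be their product with $e^{k^3t}$. By (\ref{triple}) $H(\phi_t-A\phi)=0$, and $e^{-\theta}(\phi_t-A\phi)\to0$ as $z\to\infty$. So $\phi_t=A\phi$, and $\phi=\psi$ by uniqueness. Thus for all $t<T$
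\begin{equation}\label{asym}
e^{-\theta}\psi=1+\mu^{(1)}/k+\dots\quad(k\to\infty),\qquad U=-\db\mu^{(1)},
\end{equation}
and the spatial derivatives of $e^{-\theta}\psi$ are $O(1/k)$.

\subsection{Two isotropic subspaces}

Consider $\H=L^2(\{|k|=R\})$ as a real space with the nondegenerate form (\ref{form}). Orthogonal complements are taken with respect to this form. Let $\H_+$ consist of the series $\sum_{n\ge0}a_nk^n$ with $a_0\in\R$, and $\H_-$ of the series $\sum_{n\le0}a_nk^n$ with $a_0\in i\R$. These subspaces are isotropic and complementary. Let $P_-$ be the projection onto the negative powers of $k$, and $P_+=1-P_-$.

Let $W\subset\H$ be the closed real span of the functions $\psi(z,0,\cdot)$, $z\in\C$.

\begin{lemma}\label{l-W}
The space $W$ is isotropic and contains $\psi(z,t,\cdot)$ for all $t<T$. The operator $P_-$ is compact on $W$.
\end{lemma}

{\sc Proof.} If $U(\cdot,0)$ has compact support, then by (\ref{G}) the kernel of $(1+G_kU)^{-1}G_k$ has the differential $\frac2\pi\Re(\psi(z,0,k)\psi(z',0,-k)\,dk/k)$ in $k$. Its integral over the circle vanishes, which is the isotropy. The general case follows by approximating $U(\cdot,0)$ in $\Sch$.

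For $g\in W^\perp$ we have $\langle\psi(\cdot,t),g\rangle={\cal U}(t)\langle\psi(\cdot,0),g\rangle=0$. So $\psi(z,t,\cdot)\in W$.

Let $g\in W$. Apply $\d$ to the identity $\langle\psi(z,0,\cdot),g\rangle=0$ and use the bounds on $\mu-1$. With $k=Re^{i\varphi}$ we get
$$
\Big|\int ke^{-kz}g(k)\,d\varphi\Big|\le\frac C{1+|z|}\int|e^{-kz}g(k)|\,d\varphi .
$$
Multiply by $e^{lz}$, $|l|>R$, and integrate over the ray $lz\le0$. On the left we obtain $|\int kg(k)(l-k)^{-1}d\varphi|=2\pi|P_-g(l)|$. Therefore
$$
|P_-g(l)|\le C\int\log\Big(2+\frac1{1-\cos(\varphi-\arg l)}\Big)|g|\,d\varphi\le C\|g\|_{L^2}.
$$
So $P_-$ maps $W$ boundedly into $L^\infty$, and hence is a Hilbert--Schmidt operator on $W$. \qed

Write $\mathbf x=(z,t)$, where now $t\in\R$ is arbitrary. Let $K$ be the operator of \S\ref{ss-small}, with integration over $|\kappa|>R$. A function $m_0\in\H_-$ extends holomorphically to $|k|>R$ and belongs to $L^3$ near the circle. So the equation $m=m_0+Km$ has a unique solution with bounded $m-m_0$, and $m-m_0$ is H\"older continuous. Since $b$ decreases rapidly and $R$ is large, the operator $m_0\mapsto m-m_0\in\H$ is compact, has norm less than $1$, and is smooth in $\mathbf x$.

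Let $E_{\mathbf x}\subset\H$ consist of the boundary values of the functions $e^\theta m$. These functions solve (\ref{dbar}) and have $m(\infty)\in i\R$, so $E_{\mathbf x}$ is isotropic. It is complementary to the isotropic space $e^\theta\H_+$, hence $E_{\mathbf x}^\perp=E_{\mathbf x}$. The operator $P_+$ is compact on $E_{\mathbf x}$, since the Hankel operator $P_+e^\theta P_-$ is compact.

\begin{lemma}\label{l-fred}
For every $\mathbf x$ the space $W+E_{\mathbf x}$ is closed and $\dim (W\cap E_{\mathbf x})<\infty$. For $0\le t<T$ we have $\H=W\oplus E_{\mathbf x}$. Moreover $W^\perp=W$.
\end{lemma}

{\sc Proof.} For $g\in W$ and $\eps\in E_{\mathbf x}$ we have $g=P_+(g+\eps)-P_+\eps+P_-g$. So the map $(g,\eps)\mapsto g+\eps$ is left invertible modulo compact operators, which proves the first claim.

Let $t<T$ and $0\ne\eps\in W^\perp\cap E_{\mathbf x}$. Then $e^{-\theta}\eps=ck^{-n}+\dots$ with $c\ne0$. The space $W$ contains all spatial derivatives of $\psi$. If $n=0$, then $c\in i\R$ and $\Im c=\langle\eps,\psi\rangle=0$. If $n>0$, pairing with $\d_x^n\psi$ and $\d_y\d_x^{n-1}\psi$ gives $\Im c=\Re c=0$. Both cases are impossible. Thus $(W+E_{\mathbf x})^\perp=W^\perp\cap E_{\mathbf x}=0$. Since $W\subset W^\perp$, the other claims follow. \qed

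\subsection{The Pfaffian formula}

\begin{theorem}\label{t-tau}
Let $U$ be a Schwartz solution on $[0,T)$ and $z_0\in\C$. In a neighborhood of $(z_0,T)$ there is a smooth real function $\tau$ such that $\tau>0$ and $U=2\d\db\log\tau$ for $t<T$. The Taylor series of $\tau(\cdot,T)$ at $z_0$ is not zero.
\end{theorem}

{\sc Proof.} Let $\mathbf x_0=(z_0,T)$, and let $\{n_i\}$ be a basis of ${\cal N}=W\cap E_{\mathbf x_0}$. Choose $n_i'$ with $\langle n_i,n_j'\rangle=\delta_{ij}$ which span an isotropic space ${\cal N}'$. By Lemma \ref{l-fred}, $W+E_{\mathbf x_0}={\cal N}^\perp$. Hence the isotropic space
$$
W'=(W\cap{\cal N}'^\perp)\oplus{\cal N}'
$$
is complementary to $E_{\mathbf x_0}$, and so to $E_{\mathbf x}$ for $\mathbf x$ near $\mathbf x_0$. Define $\eps_i(\mathbf x)\in E_{\mathbf x}$ by $\eps_i-n_i\in W'$, and write
$$
e^{-\theta}\eps_j=i\alpha_j+\gamma_j/k+\dots,\qquad M_{ij}=\langle\eps_i,n_j\rangle ,
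$$
with real $\alpha_j$. All these objects are smooth in $\mathbf x$. The matrix $M$ is skew-symmetric, because $\langle\eps_i-n_i,\eps_j-n_j\rangle=0$. A real combination $\sum c_i\eps_i$ lies in $W+W'={\cal N}\oplus W'$, and it lies in $W$ exactly when $Mc=0$. So $M$ is invertible for $t<T$, and its size is even.

Take the solution $e^\theta(1-K)^{-1}1$ and let $\psi'$ be its projection to $W'$ along $E_{\mathbf x}$. It is smooth in $\mathbf x$. The limit of $e^{-\theta}\psi'$ at infinity has real part $1$, and $\langle\psi',\psi'\rangle=0$. Hence $e^{-\theta}\psi'=1+\gamma'/k+\dots$.

Let $t<T$. The difference $\psi-\psi'$ lies in $E_{\mathbf x}\cap({\cal N}\oplus W')$, so $\psi=\psi'+\sum c_i\eps_i$. We have $\langle\psi,n_j\rangle=0$ and $\langle\psi',n_j\rangle=\langle\psi',\eps_j\rangle=\alpha_j$. Therefore $c=M^{-1}\alpha$ and
$$
\mu^{(1)}=\gamma'+\gamma^\top M^{-1}\alpha .
$$
The derivatives of $\eps_i$ lie in $W'$, so $dM_{ij}=\langle d\eps_i,\eps_j\rangle$. Computing this at infinity we find
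$$
\d_xM_{ij}=\Re(\gamma_i\alpha_j-\alpha_i\gamma_j),\qquad \d_yM_{ij}=-\Im(\gamma_i\alpha_j-\alpha_i\gamma_j).
$$
Thus $2\d M=\gamma\alpha^\top-\alpha\gamma^\top$ and $\d\log\det M=-\gamma^\top M^{-1}\alpha$. By (\ref{asym}),
$$
U=-\db\gamma'+2\d\db\log|\Pf M| ,
$$
where $\Pf M=1$ if ${\cal N}=0$. Solve $2\d\db\phi=-\Re\db\gamma'$ locally, with smooth real $\phi$, and put $\tau=\pm e^\phi\Pf M$.

Suppose that $\Pf M(\cdot,T)$ is flat at $z_0$. Pass to Taylor series in $x,y$ at this point. Over the field of fractions of the ring of real formal series, $M$ is skew-symmetric, singular and of even size, so its kernel has dimension at least $2$. Hence there is a nonzero vector $c$ of formal series with $Mc=0$ and $\alpha^\top c=0$. All Taylor coefficients of $\eps=\sum c_i\eps_i$ lie in $W$, and $e^{-\theta}\eps=\sum_{n\ge1}a_nk^{-n}$ with formal series $a_n$. If $a_n$ is the first nonzero one, then the identities
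$$
\langle\d_x^{2n}\eps,\eps\rangle=\langle\d_y\d_x^{2n-1}\eps,\eps\rangle=0
$$
give $a_n^2=0$. So all $a_n$ vanish. A nonzero Taylor coefficient of $c$ of lowest order now gives a nonzero element of ${\cal N}$ whose expansion at infinity vanishes. This contradicts the similarity principle. \qed

\section{On the possible rates of blow-up}

\begin{lemma}\label{l-lead}
Let $z_0$ be a blow-up point and $\tau$ the function from Theorem \ref{t-tau}. Then $\tau(z,T)=c|z-z_0|^d+O(|z-z_0|^{d+1})$ with $c>0$ and even $d\ge2$.
\end{lemma}

{\sc Proof.} The operator $A$ is the sum of a skew-symmetric operator with constant coefficients and a real vector field, bounded with all derivatives. So the flow $u_t=Au$ is well-posed in Sobolev spaces in both directions of time. By (\ref{triple}) it preserves $\int uHu$. Hence the number $n_0$ of negative eigenvalues of $-\Delta-4U(t)$, which is finite, does not depend on $t$.

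Let $Q\ge0$ be the lowest homogeneous part of $\tau(\cdot,T)$ at $z_0$, and $d$ its degree. Since $z_0$ is a blow-up point, $d>0$. Choose $r_n\to0$, and then $t_n\uparrow T$ so fast that the positive functions $\tau_n(\zeta)=r_n^{-d}\tau(z_0+r_n\zeta,t_n)$ converge to $Q$ in $C^\infty_{\rm loc}$. The form
$$
q_n(u)=\int\big(|\nabla u|^2-2u^2\Delta\log\tau_n\big)
$$
cannot be negative on $n_0+1$ functions with disjoint supports.

Suppose that $Q$ vanishes on a line. Let $\chi\in C_0^\infty$ equal $1$ near a point of this line. Put $\ell=C-\log\tau_n$, with $C$ such that $\ell\ge1$ on the support of $\chi$. Then
$$
q_n(\chi\ell)=\int\big(|\nabla(\chi\ell)|^2-2\nabla\ell\cdot\nabla(\chi^2\ell^2)\big)\le6\int\ell^3|\nabla\chi|^2-\int\chi^2|\nabla\ell|^2 .
$$
Some directional derivative of $\tau_n$ of order $d$ stays away from zero, so locally the set $\{\tau_n<\lambda\}$ has measure $O(\lambda^{1/d})$. Thus the first integral on the right is bounded. The second tends to infinity, since $\log Q\notin H^1$ near the line. Taking $n_0+1$ functions $\chi$ with disjoint supports we get a contradiction.

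So in polar coordinates $Q=r^de^{\phi(\varphi)}$ with smooth $\phi$. If $\phi$ is not constant, the operator $-\d_\varphi^2-2\phi''$ on the circle has a negative eigenvalue, because its potential is nonzero and has zero mean. Multiply the eigenfunction by slowly varying cutoffs in $\log r$. This gives $n_0+1$ functions with disjoint compact supports in $\C\setminus0$ on which $q_n<0$ for large $n$. Hence $\phi$ is constant, and $d$ is even since $Q$ is a polynomial. \qed

\begin{theorem}\label{t-rates}
Let $z_0$ be a blow-up point of a Schwartz solution on $[0,T)$.

1) The mass of $z_0$ exists and is at least $2\pi$. If $z_0$ is simple, then $U$ has the form (\ref{prof}) near $z_0$, where $z(t)$ and $f(t)$ are smooth up to $T$, $f>0$ for $t<T$ and $f(T)=0$. In particular $\M\sim2/f$.

2) In all cases, either $\M\sim c(T-t)^{-\alpha}$ with $c>0$ and rational $\alpha>0$, or $(T-t)^n\M\to\infty$ for every $n$.
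\end{theorem}

{\sc Proof.} Let $z_0=0$ and $s=T-t$. By Lemma \ref{l-lead},
$$
r^{-d}\tau(r\zeta,t)=c|\zeta|^d+O(r+sr^{-d})\quad\mbox{in }C^2(\{|\zeta|\le2\}).
$$
So for $Cs^{1/d}\le r\le r_0$, with $C$ large, we have
\begin{equation}\label{out}
\max_{|z|=r}|U|=O(r^{-2}),\qquad \int_{|z|<r}U\,dx\,dy=\pi d+O(r+sr^{-d}),
\end{equation}
the second by Green's formula. Thus the mass is $\pi d$. The point is simple exactly when $d=2$, and Lemma \ref{l-prof} gives 1).

Taking $r=Cs^{1/d}$ in (\ref{out}) we get $\M\ge c's^{-2/d}$ with $c'>0$. Hence for small $s$ the maximum defining $\M$ is attained in the disc $D_s=\{|z|^{2d}\le s\}$.

Suppose that the second alternative in 2) fails. Then $\M\le s^{-2n}$ for some $n\ge1$, along a sequence $s\to0$. For these $s$, on the disc of radius $s^n$ around any $z\in D_s$ the function $\log\tau$ differs from a harmonic function by $O(1)$, and it is bounded above. Since $\d_x^d\tau$ stays away from zero, $\tau\ge c's^{nd}$ somewhere in the concentric disc of half the radius. By Harnack's inequality there is an integer $m$ such that $\min_{D_s}\tau\ge s^m$ along the sequence.

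Let $\tau^*$ be the Taylor polynomial of $\tau$ at $(0,T)$, of so high a degree that $\tau-\tau^*=O(s^{5m})$ in $C^2(D_s)$. The function $\min_{D_s}\tau^*$ is semialgebraic in $s$. It exceeds $s^m/2$ along a sequence, and therefore for all small $s$. Consequently $U-2\d\db\log\tau^*\to0$ uniformly on $D_s$. So $\M$ differs by $o(1)$ from the semialgebraic function $\max_{D_s}|2\d\db\log\tau^*|$. The leading term of its Puiseux expansion gives the first alternative. \qed

Theorems \ref{t-main} and \ref{t-rates} together give

\begin{corollary}
A function is asymptotic, as $t\to T$, to the rate of a simple blow-up point of some Schwartz solution if and only if it is asymptotic to $1/f$, where $f$ is smooth up to $T$, positive for $t<T$ and zero at $T$. In particular, the exponents of the power rates at simple points are exactly the positive integers.
\end{corollary}

{\sc Remark 2.} We do not determine which rational exponents occur at points which are not simple. Theorems \ref{t-tau} and \ref{t-rates} are local, and make no claim about the behavior of $U$ at spatial infinity as $t\to T$.

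\end{document}
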